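\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tb}{\tilde b}
\newcommand{\tm}{\tilde m}
\newcommand{\tL}{\tilde L}
\newcommand{\uz}{\underline z}
\newcommand{\uv}{\underline v}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dv}{div}

\title[The optimal exponent of continuity]{The optimal logarithmic exponent\\ of continuity for singular diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
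We consider bounded solutions of $\pt u=\dv(k(x)\nabla G(u))$ with Neumann boundary conditions in a Lipschitz domain of $\R^d$, $d\ge3$. The function $G$ is any nondecreasing Lipschitz function, and $k$ is a measurable, symmetric, uniformly elliptic matrix. We prove that for positive times $G(u)$ is continuous up to the boundary, with modulus $|\log r|^{-\alpha}$ for every $\alpha<2/(d-2)$. The estimate depends on $G$ only through its Lipschitz constant, and it is false for $\alpha>2/(d-2)$. Thus no degeneracy of $G$ and no roughness of $k$ gives a worse exponent than a melting ball of ice.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of solutions of
\[
\pt u=\dv\big(k(x)\nabla G(u)\big),\qquad u|_{t=0}=u_0,
\]
subject to the Neumann condition
\[
k(x)\nabla G(u)\cdot\nu=0
\]
on the boundary of a bounded Lipschitz domain $B\subset\R^d$, $d\ge3$. We assume nothing about $G$ except that it is Lipschitz continuous and nondecreasing. Coclite, Holden and Risebro \cite{CHR} studied well-posedness of this problem for smooth diagonal $k$. Here $k$ is a symmetric, uniformly elliptic matrix with measurable entries.

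The solution itself need not be continuous, since nothing is smoothed where $G$ is constant. The quantity that can be regular is $G(u)$. In the language of phase transitions, $u$ is the enthalpy, $G(u)$ is the temperature, and each interval on which $G$ is constant is a change of phase. Our main result, Theorem \ref{thm:main}, is the following.

\smallskip
\textit{Let $u_0$ be bounded and $0<\alpha<2/(d-2)$. For $t,s\ge t_0>0$ and $x,y\in\overline B$,
\[
|G(u(t,x))-G(u(s,y))|\le C\Big(\log\Big(2+\frac1{|x-y|+|t-s|^{1/2}}\Big)\Big)^{-\alpha},
\]
where $C$ depends on $G$ only through its Lipschitz constant.}
\smallskip

The threshold cannot be raised, see Theorem \ref{thm:example}.

\smallskip
\textit{For $k=I$ and $G(u)=\max\{u,0\}$ there is a bounded solution for which this estimate fails for every $\alpha>2/(d-2)$.}
\smallskip

\noindent We do not settle the endpoint $\alpha=2/(d-2)$.

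Let us describe the proof. Normalize the oscillation of the temperature to $1$, and let the oscillation of the enthalpy be at most $M$. We show that the oscillation of the temperature is halved after about $M^{(d-2)/2}$ dyadic scales. The difficulty is that each temperature level has its own time scale, and for a general $G$ these time scales are unrelated to each other.

Since $k$ does not depend on $t$, time translates of a solution are solutions, and their minimum is a supersolution. This leads to Lemma \ref{lem:envelope}, which gives pointwise bounds from elliptic theory alone. In Section \ref{sec:source} we use it to prove that if the solution stays away from one of its bounds on a definite fraction of a suitable cylinder, then that bound improves. The improvement in temperature may be very small, but in that case it brings the bound closer to a large amount of enthalpy, and such steps can be counted. In Section \ref{sec:osc} we apply this result to the slower of the two ends of the range. If its hypothesis fails, then a ball of radius about $\sqrt{\tau/M}$ stays near that end for most of a time interval of length $\tau$. This ball acts as a source for the other end. Its influence decays like $|x|^{2-d}$ and is needed up to distance at most $\sqrt\tau$, which gives the factor $M^{-(d-2)/2}$.

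Continuity of the temperature has a long history. For the one-phase Stefan problem with the Laplacian, Caffarelli and Friedman \cite{CF} obtained the modulus $|\log r|^{-\alpha}$ for all $\alpha<2/(d-2)$. Theorem \ref{thm:main} gives the same range for every $G$ and $k$. Continuity in the two-phase problem is due to Caffarelli and Evans \cite{CE}, DiBenedetto \cite{DB}, Sacks \cite{Sa} and Ziemer \cite{Zi}. Baroni, Kuusi and Urbano \cite{BKU} obtained the exponent $2/(d+2)$ for that problem; see \cite{GLU} for later developments. For an arbitrary $G$, DiBenedetto and Vespri \cite{DV} proved continuity, without an explicit modulus. In dimension $d\ge3$ their argument relies on a comparison function for the Laplacian; see also \cite{GSV}. Gianazza and Vespri \cite{GV} treated measurable coefficients and finitely many changes of phase. Gianazza and Liao \cite{GL} treated uniformly separated changes of phase, with a sixfold iterated logarithm as the modulus, which improves to the two-phase modulus once only one change of phase remains in the range. Several of these papers allow time-dependent or quasilinear diffusion, which we do not. We know of no earlier logarithmic modulus for arbitrary $G$, even when $k=I$.

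Some of our tools are classical. Integration in time is the device of Baiocchi and Duvaut \cite{Du}, the logarithmic test functions come from Moser \cite{Mo}, and Lemma \ref{lem:persist} is a version of De Giorgi's lemma with initial data, cf.\ \cite{GL}. The example in Theorem \ref{thm:example} is the melting ball, whose asymptotics are known in much more detail \cite{HV,KW}. We include a short proof of the bound that we need.

\section{Singular diffusion with measurable coefficients}\label{sec:setting}

We study the problem
\begin{equation}\label{eq:problem}
\begin{cases}
\pt u=\dv(k(x)\nabla G(u)),&(t,x)\in(0,\infty)\times B,\\
k(x)\nabla G(u)\cdot\nu=0,&(t,x)\in(0,\infty)\times\partial B,\\
u(0,x)=u_0(x),&x\in B,
\end{cases}
\end{equation}
under the following assumptions:
\begin{enumerate}
\item[(A.1)] $B\subset\R^d$, $d\ge3$, is a bounded Lipschitz domain;
\item[(A.2)] $k$ is measurable and symmetric, and $\mu^{-1}I\le k(x)\le\mu I$ for some $\mu\ge1$;
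\item[(A.3)] $G$ is nondecreasing and Lipschitz continuous;
\item[(A.4)] $u_0\in L^\infty(B)$.
\end{enumerate}
We write $\cL=\dv(k\nabla\,\cdot\,)$, and $D_r$ is the ball of radius $r$ about the origin.

\begin{definition}
A bounded function $u$ is a weak solution of \eqref{eq:problem} if $G(u)\in L^2(0,T;H^1(B))$ for all $T$, and for all $\varphi\in C_c^\infty([0,\infty)\times\R^d)$,
\[
\int_0^\infty\!\!\int_B\big(u\pt\varphi-k\nabla G(u)\cdot\nabla\varphi\big)\,dxdt+\int_Bu_0\varphi(0,x)\,dx=0.
\]
\end{definition}

\begin{theorem}[\textbf{Continuity}]\label{thm:main}
Assume (A.1)--(A.4), and let $u$ be the weak solution of \eqref{eq:problem}. Let $0<\alpha<2/(d-2)$ and $t_0>0$. Then $G(u)$ has a representative such that
\[
|G(u(t,x))-G(u(s,y))|\le C\Big(\log\Big(2+\frac1{|x-y|+|t-s|^{1/2}}\Big)\Big)^{-\alpha}
\]
for $t,s\ge t_0$ and $x,y\in\overline B$. The constant $C$ depends only on $\alpha$, $t_0$, $B$, $\mu$, and upper bounds for $\norm{u_0}_{L^\infty}$ and the Lipschitz constant of $G$.
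\end{theorem}

The proof is completed in Section \ref{sec:osc}. We begin with two standard reductions.

First, let $G_\eta(u)=G(u)+\eta u$ with $0<\eta\le1$. The corresponding problem is uniformly parabolic. Its solution $u_\eta$ satisfies $|u_\eta|\le\norm{u_0}_{L^\infty}$, and $\nabla G_\eta(u_\eta)$ is bounded in $L^2$ uniformly in $\eta$. For $t>0$ the solution is continuous, and $\pt u_\eta$ is locally in $L^2$ because $k$ is symmetric and independent of $t$; see \cite{LSU,Va}. Put $w_\eta=G_\eta(u_\eta)$. Ole\u{\i}nik's test function $\int_t^T(w_\eta-w_{\eta'})\,ds$ gives
\[
\int_0^T\!\!\int_B(u_\eta-u_{\eta'})(w_\eta-w_{\eta'})\,dxdt\le0,\qquad\text{hence}\qquad\norm{w_\eta-w_{\eta'}}_{L^2}^2\le C(\eta+\eta').
\]
This also holds for $\eta'=0$ and any weak solution $u$. By monotonicity it follows that the weak solution exists and is unique, and that $w_\eta\to G(u)$ in $L^2$. So we may assume that $G$ is bi-Lipschitz, provided no constant depends on the lower bound for $G'$. Moving a constant factor into $k$, we also assume $G'\le1$.

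Second, near a boundary point we can write $B=\{x_d>\gamma(x')\}$. The map $x\mapsto(x',x_d-\gamma(x'))$ has Jacobian $1$. After this change of variables and an even reflection, $u$ solves an equation of the same type in a full ball, with a larger $\mu$. It is therefore enough to prove an interior estimate.

We shall work with the distance from $u$ to one of its bounds, in the following normalization. Let $g\colon[0,b(1)]\to[0,1]$ be an increasing bi-Lipschitz bijection with inverse $b$, and assume that
\begin{equation}\label{eq:norm}
g'\le1,\qquad b(1)\le M.
\end{equation}
Put $m(\sigma)=b(\sigma)/\sigma\ge1$. This is the time scale of the level $\sigma$. A \emph{solution} in a cylinder is a continuous function $z$ with values in $[0,b(1)]$ such that $v=g(z)\in L^2_tH^1_x$, $\pt z\in L^2$ and $\pt z=\cL v$. For a \emph{supersolution} we require $\pt z\ge\cL v$ instead. The letter $v$ always denotes $g(z)$. These notions are invariant under $(t,x)\mapsto(r^2t,rx)$ and translations.

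Testing with an approximation of the sign of $v_1-v_2$ shows in the usual way that the minimum of two supersolutions is a supersolution, and that two solutions satisfy
\begin{equation}\label{eq:kato}
\pt(z_1-z_2)_+\le\cL(v_1-v_2)_+.
\end{equation}
In particular $\min\{z,b(\ell)\}$ is a supersolution, and integration in time gives
\begin{equation}\label{eq:duvaut}
\cL\int_{t_0}^{t_1}\min\{v,\ell\}\,dt\le\big(b(\ell)-z(t_0)\big)_+.
\end{equation}

We use the following elliptic estimates, with constants depending on $d$ and $\mu$. If $0\le Y\in H^1(D_{2r})$, then by \cite[Chapter 4]{HL},
\begin{align}
\cL Y\le f\quad&\Longrightarrow\quad r^{-d}\int_{D_r}Y\,dx\le C\Big(\inf_{D_r}Y+r\norm f_{L^d(D_{2r})}\Big),\label{eq:harnack}\\
\cL Y\ge-f\quad&\Longrightarrow\quad\sup_{D_r}Y\le C\Big(r^{-d}\int_{D_{2r}}Y\,dx+r\norm f_{L^d(D_{2r})}\Big).\label{eq:locmax}
\end{align}
By \cite{LSW}, the Dirichlet Green function of $-\cL$ in a bounded domain is at most $C|x-y|^{2-d}$. Moreover, for $\rho\le R$ the $\cL$-harmonic function in $D_{2R}\setminus\overline D_\rho$ with boundary values $1$ on $\partial D_\rho$ and $0$ on $\partial D_{2R}$ is at most $C(\rho/|x|)^{d-2}$, and it is at least $c(\rho/|x|)^{d-2}$ for $|x|\le R$.

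Let $\psi\ge0$ be Lipschitz and nonincreasing, let $q\ge0$ be a bounded Borel function with $\psi^2\le q|\psi'|$ a.e., and put $\Psi(z)=\int_z^{b(1)}\psi(g(s))\,ds$. Testing a supersolution with $\psi(v)\xi^2$, where $\xi=\xi(x)\in H^1_0\cap L^\infty$, and using Young's inequality, we obtain
\begin{equation}\label{eq:energy}
\frac d{dt}\int\Psi(z)\xi^2\,dx+c\int|\psi'(v)||\nabla v|^2\xi^2\,dx\le C\int q(v)|\nabla\xi|^2\,dx.
\end{equation}

The next lemma concerns the minimum of a solution over a time interval.

\begin{lemma}\label{lem:envelope}
Let $z$ be a solution in $[t_0,t_1]\times D_r$, $r\ge2$. Put $\uz(x)=\min_{t_0\le t\le t_1}z(t,x)$ and $\uv=g(\uz)$.

\textup{(i)} If $\psi^2\le q_0|\psi'|$ for a constant $q_0$, and $\xi\,\psi(v(t_0))=0$, then
\[
\int\Psi(\uz)\xi^2\,dx\le Cq_0(t_1-t_0)\int_{\{\psi(\uv)>0\}}|\nabla\xi|^2\,dx.
\]

\textup{(ii)} For $0<\ell\le1$,
\[
\ell\,\big|\{\uv\ge\ell\}\cap D_1\big|\le C\inf_{D_1}v(t_1)+\frac C{t_1-t_0}\norm{(b(\ell)-\uz)_+}_{L^d(D_2)}.
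\]
\end{lemma}

\begin{proof}
(i) For $h>0$ let $z^h(t)=\min\{z(t-jh):j=0,1,\dots,\ t-jh\ge t_0\}$. Between the times $t_0+jh$ this is a supersolution. At those times it is replaced by its minimum with $z(t_0)$. This does not change $\Psi(z^h)\xi^2$, because $\Psi$ is nonincreasing and $\Psi(z(t_0))\xi=0$. Integrate \eqref{eq:energy} for $z^h$ with $q=q_0\mathbf 1_{\{\psi>0\}}$, and use $z^h\ge\uz$. Since $z^h(t_1)\to\uz$ as $h\to0$, the claim follows.

(ii) Now let $z^h(t)$ be the minimum of $b(\ell)$ and of all $z(t+jh)$ with $j\ge0$ and $t+jh\le t_1$. This is a supersolution between finitely many times, at which it jumps upwards. Hence $Y=\int_{t_0}^{t_1}g(z^h)\,dt$ satisfies
\[
\cL Y\le z^h(t_1)-z^h(t_0)\le(b(\ell)-\uz)_+.
\]
Also, by continuity of $v$,
\[
(t_1-t_0)\min\{\uv,\ell\}\le Y\le(t_1-t_0)\big(v(t_1)+o(1)\big)\qquad\text{as $h\to0$},
\]
uniformly in $D_1$. Apply \eqref{eq:harnack} and let $h\to0$.
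\end{proof}

We also need to know that a lower bound for $z$ persists, however flat $g$ may be.

\begin{lemma}\label{lem:persist}
There is $\lambda_0=\lambda_0(d,\mu)>0$ with the following property. If $z$ is a solution in $[t_0,t_1]\times D_1$, $z(t_0)\ge s>0$ in $D_1$, and $t_1-t_0\le\lambda_0s/g(s)$, then $z\ge s/2$ in $[t_0,t_1]\times D_{1/2}$.
\end{lemma}

\begin{proof}
Let $\ell=g(s)$, $\tau=t_1-t_0$, $r_n=(1+2^{-n})/2$ and $s_n=r_ns$. Put
\begin{gather*}
f_n=\frac{(g(s_n)-v)_+}{\ell},\qquad Z_n=\frac1\tau\int_{t_0}^{t_1}\!\!\int_{D_{r_n}}f_n^{1/2}\,dxdt,\\
a_n=\sup_t|\{z(t)<s_n\}\cap D_{r_n}|.
\end{gather*}
We use \eqref{eq:energy} with $\psi(v)=f_n^{1/2}+(s_n-b(v))_+/s$ and a cut-off $\zeta$ between $D_{r_{n+1}}$ and $D_{r_n}$. (Replace $f_n^{1/2}$ by $(f_n+\eta)^{1/2}-\eta^{1/2}$ and let $\eta\to0$.) Here $\psi\le2$ and $|\psi'|\ge f_n^{-1/2}/(2\ell)$ where $\psi>0$, so we may take $q=8\ell f_n^{1/2}$. Moreover $\Psi(z)\ge(s_n-z)_+^2/(2s)$ and $\Psi(z(t_0))=0$. Therefore
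\[
4^{-n}s\,a_{n+1}+\ell\iint|\nabla(f_n^{3/4}\zeta)|^2\,dxdt\le C4^n\ell\tau Z_n.
\]
At each time, the H\"older and Sobolev inequalities give
\[
\int_{D_{r_{n+1}}}f_{n+1}^{1/2}\,dx\le C\Big(\int|\nabla(f_n^{3/4}\zeta)|^2\,dx\Big)^{1/3}a_{n+1}^{\frac23+\frac2{3d}}.
\]
Hence $a_{n+1}\le C16^n\lambda_0Z_n$ and $Z_{n+1}\le C^{n+1}\lambda_0^{2/3}Z_n^{1+2/(3d)}$. Since $Z_0\le|D_1|$, a small $\lambda_0$ gives $Z_n\le C32^{-n}$ by induction. Thus $a_n\to0$.
\end{proof}

\section{Lower bounds from a source}\label{sec:source}

It is enough to consider $1/d<\alpha<2/(d-2)$. Fix $\beta$ and $\eps\in(0,1/2)$ such that
\begin{equation}\label{eq:param}
5\eps+(1+5\eps)\frac{d-2}{2-\eps}\le\beta<\frac1\alpha,
\end{equation}
and put
\[
\Lambda=M^\eps,\qquad\delta=M^{-\beta}\ge M^{-d}.
\]
Constants may depend on $d,\mu,\beta,\eps$ and on the parameters $C_0,\vt$ below, but not on $g$ or $M$. We always assume that $M$ is large in terms of these constants.

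We say that $z$ \emph{makes progress} in a set if one of the following holds throughout that set:
\begin{enumerate}
\item[(P.1)] $v\ge c\delta$;
\item[(P.2)] $v\ge c\ell$ for some $\ell\in[M^{-C},1/2]$ with $b(2\ell)\ge b(\delta)/\log^2M$;
\item[(P.3)] $z\ge b(\delta)/4$.
\end{enumerate}
Our hypothesis will be that, for a level $\kappa$ and certain times $\tau$,
\begin{equation}\label{eq:source}
\big|\{v\ge\kappa\}\cap\big((-\tau,0)\times D_1\big)\big|\ge\vt\tau|D_1|.
\end{equation}

\begin{proposition}\label{prop:source}
Given $C_0\ge1$ and $\vt\in(0,1)$, there is $\theta\in(0,1)$ with the following property. Assume that $\Lambda^2\delta\le\kappa\le1/2$ and $b(\kappa)\le C_0b(\kappa/4)$, and put
\[
\Phi=\int_{\kappa/\Lambda}^{\kappa/2}m(\sigma)\frac{d\sigma}\sigma.
\]
Then there is a time $S\in[\Phi/2,M^C]$, independent of the solution, such that every solution in $[-S,0]\times D_{32}$ that satisfies \eqref{eq:source} for all $\tau\in[\theta S,S]$ makes progress in $[-c,0]\times D_{1/2}$.
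\end{proposition}

Enthalpy stored at extremely low levels has to be treated separately. For this purpose let
\[
\sigma_1=M^{-(d+1)(d+5)},\qquad\sigma_0=\sigma_1^{5d},\qquad\tb=(b-s_*)_++\varsigma,
\]
where either $s_*=\varsigma=0$, or $s_*=b(\sigma_1)$ and $\varsigma=M^{-d-3}$. We call $\tb$ \emph{admissible} on $I\times D_r$ if
\[
\norm{(s_*-\min\nolimits_Iz)_+}_{L^d(D_r)}\le\varsigma.
\]
The first choice, $\tb=b$, is always admissible. The second is needed only in the last case of the proof of the proposition. We write
\[
\tm(\sigma)=\tb(\sigma)/\sigma,\qquad\tL(\sigma)=\tb(2\sigma)-\tb(\sigma).
\]
Note that $\sigma/2\le\tb(\sigma)\le2M$ for $\sigma\ge2\sigma_1$. For $r\le32$, admissibility implies
\begin{equation}\label{eq:adm}
\norm{(b(\sigma)-\min\nolimits_Iz)_+}_{L^d(D_r)}\le C\tb(\sigma).
\end{equation}
If $\tb$ is admissible on $I\times D_{2r}$, $1\le r\le16$, then \eqref{eq:energy} with $\psi=((v+\sigma)^{-1}-(\kappa+\sigma)^{-1})_+$ and $q=1$ gives
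\begin{equation}\label{eq:log}
\int_I\int_{D_r\cap\{v<\kappa\}}\frac{|\nabla v|^2}{(v+\sigma)^2}\,dxdt\le C\Big(|I|+\frac{\tb(\kappa)}\sigma\Big).
\end{equation}

We first consider a level $\ell$ that is fast compared with the levels above it.

\begin{lemma}\label{lem:fast}
There are $\theta\le\vt/4$ and $K$ with the following property. Let $\ell\le\kappa/4$ and $S=\int_\ell^{\kappa/2}d\tb(\sigma)/\sigma$, and assume that
\[
\tm(\kappa)\le C_0S,\qquad K\tm(\ell)\le S.
\]
If $\tb$ is admissible on $[-S,0]\times D_8$ and \eqref{eq:source} holds for all $\tau\in[\theta S,S]$, then $v\ge c\ell$ in $[-\theta S/2,0]\times D_1$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a cut-off between $D_1$ and $D_2$, and put
\[
\xi_t=\zeta\min\{1,(4v(t)/\kappa-3)_+\},\qquad E(t)=\int|\nabla\xi_t|^2\,dx.
\]
By \eqref{eq:log} with $\sigma=\kappa$ we have $\int_{-S}^0E\,dt\le CS$. Let $\mathcal G$ be the set of times at which $|\{v(t)\ge\kappa\}\cap D_1|\ge\vt|D_1|/2$. Condition \eqref{eq:source} implies $|\mathcal G\cap(-\tau,0)|\ge\vt\tau/2$, and thus $|\mathcal G\cap(-\tau,-\vt\tau/4)|\ge\vt\tau/4$. Taking $\theta=(\vt/4)^n$ and summing over $\tau=(\vt/4)^jS$, $0\le j<n$, we find
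\[
\int_{\mathcal G\cap(-S,-\theta S)}\frac{dt}{|t|}\ge\frac{n\vt}4.
\]
So there is $t_0\in\mathcal G\cap(-S,-\theta S)$ with $|t_0|E(t_0)\le CS/n$.

Apply Lemma \ref{lem:envelope}(i) on $[t_0,0]$ with $\xi=\xi_{t_0}$, $q_0=1$ and
\[
\psi(\sigma)=\big((\sigma+\ell)^{-1}-(3\kappa/4+\ell)^{-1}\big)_+.
\]
Since $\psi(\sigma)\ge1/(8\sigma)$ on $[\ell,\kappa/2]$, we have $\Psi(\uz)\ge S/8$ where $\uv<\ell$. Hence $\int_{\{\uv<\ell\}}\xi_{t_0}^2\,dx\le C/n$. We fix $n$ so large that this gives $|\{\uv\ge\ell\}\cap D_1|\ge\vt|D_1|/4$.

For $t\in[-\theta S/2,0]$, Lemma \ref{lem:envelope}(ii) on $[t_0,t]$ and \eqref{eq:adm} now yield
\[
c\ell\le\inf_{D_1}v(t)+\frac{C\tb(\ell)}{\theta S}\le\inf_{D_1}v(t)+\frac{C\ell}{\theta K}.
\]
It remains to choose $K$ large.
\end{proof}

If the time interval is long, the source reaches every point, and it removes most of the set where $z$ lies below a slow level.

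\begin{lemma}\label{lem:melt}
Let $r\in\{2,8\}$ and let $H$ be large. Assume that \eqref{eq:source} holds for some $\tau\ge H\tm(\kappa)$, and that $\tb$ is admissible on $[-\tau,0]\times D_{4r}$. Put $\uz=\min_{[-\vt\tau/2,0]}z$, and let $\sigma\le\kappa/(2H)$. Then
\begin{equation}\label{eq:melt1}
\int_{D_r}(b(\sigma)-\uz)_+\,dx\le C\tau\sigma.
\end{equation}
If $0\le s'<b(\sigma)$ and $\lambda:=\tau\sigma/(b(\sigma)-s')\le1$, then
\begin{equation}\label{eq:melt2}
|\{\uz<s'\}\cap D_r|\le C\Big(\frac\lambda{\log^2H}+\lambda^{2d+1}\Big).
\end{equation}
The constants do not depend on $H$.
\end{lemma}

\begin{proof}
Let $I=(-\tau,-\vt\tau/2)$ and $V=\int_I\min\{v,\kappa\}\,dt$. By \eqref{eq:source}, the mean of $V$ over $D_1$ is at least $\vt\kappa\tau/2$. By \eqref{eq:duvaut}, \eqref{eq:harnack} and \eqref{eq:adm},
\[
\inf_{D_{2r}}V\ge c\kappa\tau-C\tb(\kappa)\ge2c_0\kappa\tau
\]
for some $c_0>0$, if $H$ is large. So at each point of $D_{2r}$ we have $v\ge c_0\kappa$ on a set of times in $I$ of measure at least $c_0\tau$. Assume that $H\ge c_0^{-2}$, and define
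\[
\omega_t=\min\Big\{1,\frac{2\log_+(Hv(t)/\kappa)}{\log H}\Big\},\qquad E(t)=\int_{D_{2r}}|\nabla\omega_t|^2\,dx.
\]
Then $\omega_t=0$ where $v(t)\le\kappa/H$, and $\omega_t=1$ where $v(t)\ge c_0\kappa$. Using \eqref{eq:log} at the level $\kappa/H$, we get
\begin{equation}\label{eq:weights}
\int_I\omega_t^2\,dt\ge c_0\tau\quad\text{in $D_{2r}$},\qquad\int_IE(t)\,dt\le\frac{C\tau}{\log^2H}.
\end{equation}

For $t\in I$ let $\uz_t=\min_{[t,0]}z$, so that $\uz_t\le\uz$. Apply Lemma \ref{lem:envelope}(i) on $[t,0]$ with $\psi=(1-v/(2\sigma))_+$, $q_0=2\sigma$ and $\xi=\zeta\omega_t$, where $\zeta$ is a cut-off between $D_r$ and $D_{2r}$. This gives
\[
\int_{D_r}(b(\sigma)-\uz)_+\,\omega_t^2\,dx\le C\tau\sigma(1+E(t)).
\]
Integration over $I$ and \eqref{eq:weights} prove \eqref{eq:melt1}.

Next let $n=2d+1$ and $L=b(\sigma)-s'$. For $0\le j\le n$ put $s_j=b(\sigma)-jL/n$, $r_j=2r-jr/n$, and
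\[
a_j=\int_{D_{r_j}\cap\{\uz_t<s_j\}}\omega_t^2\,dx.
\]
For $j<n$ we use
\[
\psi(v)=\min\{1,(s_j-b(v))_+/L\}+(1-v/g(s_j))_+.
\]
Here $q_0=4\sigma$ is allowed, $\psi(v)=0$ for $z\ge s_j$, and $\Psi(z)\ge L/(2n^2)$ for $z\le s_{j+1}$. Lemma \ref{lem:envelope}(i), with $\xi$ equal to $\omega_t$ times a cut-off between $D_{r_{j+1}}$ and $D_{r_j}$, gives $a_{j+1}\le C\lambda(a_j+E(t))$. Therefore
\[
\int_{D_r\cap\{\uz<s'\}}\omega_t^2\,dx\le a_n\le C(\lambda E(t)+\lambda^n).
\]
Integration over $I$ proves \eqref{eq:melt2}.
\end{proof}

\begin{lemma}\label{lem:slow}
There are $\lambda\in(0,1)$ and $K'$ with the following property. Assume that $\ell'\le\kappa/2$ and
\[
\tL(\ell')\ge K'\big(\ell'\tm(\kappa)+\varsigma\big).
\]
Then there is a level $\ell$, independent of the solution, with
\[
\ell'\big(\tL(\ell')/M\big)^{4d}\le\ell\le\ell',\qquad\tL(\ell)\ge\tL(\ell'),
\]
such that the following holds for $S=\lambda\tL(\ell)/(2\ell)$. If $\tb$ is admissible on $[-S,0]\times D_8$ and \eqref{eq:source} holds for $\tau=S$, then $v\ge c\ell$ in $[-\vt S/4,0]\times D_1$.
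\end{lemma}

\begin{proof}
Let $\gamma=1/(4d)$, and choose $\ell$ among the numbers $2^{-i}\ell'$, $i\ge0$, so as to maximize $\tL(\ell)\ell^\gamma$. Since $\tL\le M$, the maximum is attained and $\ell$ has the stated properties. With $L=\tL(\ell)$ we also have
\begin{equation}\label{eq:tempered}
\tL(2^{-i}\ell)\le2^{\gamma i}L,\qquad i\ge1.
\end{equation}
Let $\lambda$ be small, let $\log^2H=\lambda^{-2d}$, and put $K'=4H/\lambda$. Then $S\ge H\tm(\kappa)$. Since $\tL(\ell')\le\tb(\kappa)$, we also have $2\ell\le\kappa/(2H)$. Apply Lemma \ref{lem:melt} with $r=2$, $\sigma=2\ell$ and $s'=b(2\ell)-L\ge b(\ell)$. It gives
\[
\eta:=|\{\uz<b(\ell)\}\cap D_2|\le C\lambda^{2d+1}.
\]

For $i\ge1$ let $f_i(x)$ be the length of the part of $[b(2^{-i}\ell),b(2^{1-i}\ell)]$ that lies above $\max\{\uz(x),s_*\}$. Then
\[
(b(\ell)-\uz)_+\le(s_*-\uz)_++\sum_{i\ge1}f_i.
\]
Each $f_i$ vanishes outside $\{\uz<b(\ell)\}$ and is at most $2^{\gamma i}L$, by \eqref{eq:tempered}. By \eqref{eq:melt1}, $\int_{D_2}f_i\,dx\le CS2^{-i}\ell\le C2^{-i}L$. Hence
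\[
\int_{D_2}f_i^d\,dx\le C(2^{\gamma i}L)^d\min\{\eta,2^{-i}\}\le C(2^{\gamma i}L)^d\eta^{1/2}2^{-i/2}.
\]
Taking $d$th roots and summing, we obtain
\[
\norm{(b(\ell)-\uz)_+}_{L^d(D_2)}\le\varsigma+CL\eta^{1/(2d)}\le C\lambda^{1+1/(2d)}L=C\lambda^{1/(2d)}S\ell.
\]
For $t\in[-\vt S/4,0]$, Lemma \ref{lem:envelope}(ii) on $[-\vt S/2,t]$ gives
\[
\ell(|D_1|-\eta)\le C\inf_{D_1}v(t)+C\lambda^{1/(2d)}\ell.
\]
The constants here do not depend on $\lambda$, so a small $\lambda$ completes the proof.
\end{proof}

One of Lemmas \ref{lem:fast} and \ref{lem:slow} applies unless most of the enthalpy lies below the level $\sigma_0$.

\begin{lemma}\label{lem:select}
Assume that $\Lambda^2M^{-d-1}\le\kappa\le1/2$ and
\[
\tb(\kappa)\le C_0\tb(\kappa/4),\qquad\tb(\sigma_0)\le\tfrac12\tb(\kappa/\Lambda^2).
\]
Put $\tilde\Phi=\int_{\kappa/\Lambda}^{\kappa/2}\tm\,d\sigma/\sigma$. There are $\ell\in[M^{-C},\kappa/2]$ and $S\ge\tilde\Phi/2$, independent of the solution, satisfying one of the conditions
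\begin{enumerate}
\item[(a)] $\ell\ge\kappa/\Lambda^2$ and $S=\int_\ell^{\kappa/2}d\tb(\sigma)/\sigma$,
\item[(b)] $\tL(\ell)\ge\tb(\kappa/\Lambda^2)/\log^2M$ and $S\le\tL(\ell)/\ell$,
\end{enumerate}
such that the following holds. If $\tb$ is admissible on $[-S,0]\times D_8$ and \eqref{eq:source} holds for all $\tau\in[\theta S,S]$, then $v\ge c\ell$ in $[-cS,0]\times D_1$.
\end{lemma}

\begin{proof}
Integration over $[\kappa/4,\kappa/2]$ shows that
\begin{equation}\label{eq:Philow}
\tilde\Phi\ge2\tb(\kappa/4)/\kappa\ge\max\{1/4,\,2\tm(\kappa)/C_0\}.
\end{equation}
Let $F(\ell)=\int_\ell^{\kappa/2}\tm\,d\sigma/\sigma$, and take $K\ge1$ from Lemma \ref{lem:fast}. Suppose first that $F(\ell)\ge2K\tm(\ell)$ for some $\ell\in[\kappa/\Lambda^2,\kappa/\Lambda]$. Integration by parts gives
\[
S:=\int_\ell^{\kappa/2}\frac{d\tb(\sigma)}\sigma\ge F(\ell)-\tm(\ell)\ge\frac12F(\ell)\ge\max\{K\tm(\ell),\tilde\Phi/2\}.
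\]
By \eqref{eq:Philow}, Lemma \ref{lem:fast} applies, and we are in case (a).

Otherwise $-\ell F'(\ell)=\tm(\ell)>F(\ell)/(2K)$ on the whole interval, so that
\[
\tm(\kappa/\Lambda^2)\ge\Lambda^{1/(2K)}\tilde\Phi/(2K).
\]
Cover $[\sigma_0,\kappa/\Lambda^2]$ by $O(\log M)$ dyadic intervals. One of them, $[\ell',2\ell']$ with $\sigma_0/2\le\ell'\le\kappa/(2\Lambda^2)$, satisfies
\[
\tL(\ell')\ge\tb(\kappa/\Lambda^2)/\log^2M\ge M^{-d-2}.
\]
Then $\tL(\ell')\ge M\varsigma$ and $\tL(\ell')/\ell'\ge\Lambda^{1/(4K)}\tilde\Phi$. By \eqref{eq:Philow}, Lemma \ref{lem:slow} applies for large $M$, and we are in case (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:source}]
We take $\theta$ from Lemma \ref{lem:fast}.

\emph{Case 1: $b(\sigma_0)\le\frac12b(\kappa/\Lambda^2)$.} Apply Lemma \ref{lem:select} with $\tb=b$. Since $\kappa/\Lambda^2\ge\delta$, case (a) gives (P.1) and case (b) gives (P.2). In both cases $1/8\le S\le M/\ell\le M^C$.

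In the remaining cases $b(\sigma_0)\ge b(\delta)/2\ge\delta/2$, so it suffices to prove $z\ge b(\sigma_0)/2$, which gives (P.3). Note that $m(\kappa)$ and $\Phi$ are at most $M^{d+1}$.

\emph{Case 2: $b(2\ell')-b(\ell')>M^{d+2}\ell'$ for some $\ell'\in[\sigma_1/2,\kappa/2]$.} Lemma \ref{lem:slow} applies with $\tb=b$. It provides a level $\ell\ge(\sigma_1/2)^{4d+1}$ and a time $S\in[\Phi,M^C]$, and it shows that $v\ge c\ell\ge\sigma_0$ in $[-\vt S/4,0]\times D_1$.

\emph{Case 3: there is no such $\ell'$.} Let $S=M^{d+4}$ and $\tau_1=\vt S/2$. Use \eqref{eq:melt1} with $\tb=b$, $r=8$, $\tau=S$, $\sigma=\sigma_1$ and a fixed $H$. It gives
\[
\norm{(b(\sigma_1)-\min\nolimits_{[-\tau_1,0]}z)_+}_{L^d(D_8)}\le M(CS\sigma_1)^{1/d}\le M^{-d-3}.
\]
So the second choice of $\tb$ is admissible on $[-\tau_1,0]\times D_8$, and we use it from now on. By the assumption of this case,
\begin{equation}\label{eq:noslow}
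\tL(\sigma)\le M^{d+2}\sigma\qquad\text{for all $\sigma\le\kappa/2$}.
\end{equation}

Let $f(t)=|\{v(t)\ge\kappa\}\cap D_1|/|D_1|$, and let $t^*$ maximize $\int_{-\tau_1}^t(f-\vt/2)\,dt'$ over $t\in[-\tau_1,0]$. By \eqref{eq:source} with $\tau=\tau_1$, the maximum is at least $\vt\tau_1/2$. Hence $t^*+\tau_1\ge\vt\tau_1/2$, and
\[
\int_{t^*-\tau}^{t^*}f\,dt\ge\frac{\vt\tau}2\qquad\text{for $0<\tau\le\vt\tau_1/2$}.
\]
Since $M^{-d-1}/2\le\tb\le2M$ on $[\kappa/M,\kappa]$, there is $\kappa_1$ in this interval with $\tb(\kappa_1)\le4^{d+4}\tb(\kappa_1/4)$. Also $\tb(\sigma_0)=\varsigma\le\frac12\tb(\kappa_1/\Lambda^2)$.

We apply Lemma \ref{lem:select} with $\kappa_1$, $4^{d+4}$ and $\vt/2$ in place of $\kappa$, $C_0$ and $\vt$, and with the time origin moved to $t^*$. Let $\ell$ and $S'$ be the level and time that it provides. In both of its cases, \eqref{eq:noslow} gives $\ell\ge M^{-2d-4}$ and $1/8\le S'\le M^{d+3}\le\vt\tau_1/2$. So its hypotheses hold, and $v\ge c\ell\ge\sigma_0$ in $D_1$ at the time $t^*-cS'$. Finally $S\le\lambda_0b(\sigma_0)/\sigma_0$, so Lemma \ref{lem:persist} gives $z\ge b(\sigma_0)/2$ in $[t^*-cS',0]\times D_{1/2}$.
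\end{proof}

\section{Reduction of the oscillation}\label{sec:osc}

Let $Q_r=[-r^2,0]\times D_r$. If $z^-=z$ is a solution, then so is $z^+=b(1)-z$, with $v^+=1-v$ and with $g^+(s)=1-g(b(1)-s)$ in place of $g^-=g$. The function $g^+$ also satisfies \eqref{eq:norm}.

\begin{proposition}\label{prop:step}
There is a constant $C_1$ such that, for large $M$ and every solution in $Q_{M^{C_1}}$, one of $z^-$ and $z^+$ makes progress in $Q_{M^{-C_1}}$.
\end{proposition}

\begin{proof}
Since $\sigma\le b^\pm(\sigma)\le M$, there are levels $\kappa^\pm\in[\Lambda^{-2},\Lambda^{-1}]$ with $b^\pm(\kappa^\pm)\le4^{3/\eps}b^\pm(\kappa^\pm/4)$. Let $\Phi^\pm$ be the corresponding integrals in Proposition \ref{prop:source}. By symmetry we may assume that $\Phi^-\ge\Phi^+$.

Let $\vt$ be a small constant, to be fixed in Step 4. The constants denoted by $C$, $c$, $c_1$, $c_2$ and $\eps_1$ in Steps 1--4 do not depend on $\vt$, except for exponents of $M$. The symbol $o(1)$ refers to $M\to\infty$ with $\vt$ fixed.

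Apply Proposition \ref{prop:source} to $z^-$ at the level $\kappa^-$. If its hypothesis holds, we are done. Otherwise \eqref{eq:source} fails for $z^-$ at some $\tau$ with $\theta\Phi^-/2\le\tau\le M^C$. We shall show that $z^+$ then makes progress. From now on $z,v,g,b,m$ refer to $z^+$.

\emph{Step 1: a source on a ball.} Define $\rho$ by
\[
4\rho^2=\max\{1,\tau/(\Lambda^4M)\}.
\]
The mean of $W=\int_{-\tau}^0\min\{v^-,1/2\}\,dt$ over $D_1$ is at most $(\kappa^-+\vt)\tau\le2\vt\tau$. If $2\rho>1$, then \eqref{eq:duvaut} and \eqref{eq:harnack} bound its mean over $D_{2\rho}$ by $C(\vt\tau+M\rho^2)\le C\vt\tau$. In either case,
\begin{equation}\label{eq:mostly}
\big|\{v\le1/2\}\cap\big((-\tau,0)\times D_{2\rho}\big)\big|\le C\vt\tau\rho^d.
\end{equation}

By the definition of $\Phi^+$ there is $\kappa_0\in[\kappa^+/\Lambda,\kappa^+/2]$ with $m(\kappa_0)\le2\Phi^+/\log\Lambda$. Thus $\kappa_0\ge\Lambda^{-3}$, and
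\[
m(\kappa_0)\le\min\Big\{\frac{4\tau}{\theta\log\Lambda},\,\Lambda^3M\Big\}.
\]
Using the first bound if $2\rho=1$ and the second otherwise, we see that
\begin{equation}\label{eq:fastball}
m(\kappa_0)\rho^2=o(1)\,\tau.
\end{equation}
By \eqref{eq:duvaut}, the function $\Theta_0=\int_{-\tau}^0(\kappa_0-v)_+\,dt$ satisfies $\cL\Theta_0\ge-b(\kappa_0)$. So \eqref{eq:locmax}, \eqref{eq:mostly} and \eqref{eq:fastball} give
\begin{equation}\label{eq:ball}
\Theta_0\le C\vt\kappa_0\tau\qquad\text{in $\overline D_\rho$}.
\end{equation}

\emph{Step 2: the range of the source.} Let $\eps_1\in(0,1)$ be a small constant, to be fixed in Step 3. For $0<\sigma\le\kappa_0$ put
\[
N(\sigma)=(\kappa_0/\sigma)^{1/(d-2)},\qquad h(\sigma)=m(\sigma)N(\sigma)^{2-\eps}\rho^2.
\]
The function $h$ is continuous and tends to infinity as $\sigma\to0$. By \eqref{eq:fastball}, $h(\sigma)\le(\kappa_0/\sigma)^3o(1)\tau$. Let $\sigma_*$ be the largest solution of $h(\sigma)=\eps_1\tau$. Then $\sigma_*/\kappa_0=o(1)$. Since $m\ge1$ and $\tau/\rho^2\le\Lambda^5M$, condition \eqref{eq:param} gives
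\begin{equation}\label{eq:gain}
\sigma_*\ge\Lambda^{-3}(\Lambda^5M)^{-(d-2)/(2-\eps)}\ge\Lambda^2\delta.
\end{equation}
This is the estimate that determines the exponent. From $h(4\sigma_*)\le h(\sigma_*)$ we also get
\begin{equation}\label{eq:doubling}
b(4\sigma_*)\le64\,b(\sigma_*).
\end{equation}

Put $N_*=N(\sigma_*)$, $\rho_2=\rho N_*^{-\eps/2}$, $R=\rho_2N_*$, and
\[
\pi(x)=\kappa_0\min\{1,(\rho_2/|x|)^{d-2}\}.
\]
Then $m(\sigma_*)R^2=\eps_1\tau$, and $\pi=\sigma_*$ on $\partial D_R$. For $\rho_2\le|x|\le R$, the inequality $h(\pi(x))\le\eps_1\tau$ reads
\begin{equation}\label{eq:content}
b(\pi(x))\le\eps_1\tau\,\pi(x)|x|^{-2}(|x|/R)^\eps.
\end{equation}

\emph{Step 3: comparison.} Let $\rho_1=c\rho_2$ and $A=D_{2R}\setminus\overline D_{\rho_1}$. Let $p$ be $\cL$-harmonic in $A$, with $p=\kappa_0$ on $\partial D_{\rho_1}$ and $p=0$ on $\partial D_{2R}$. If the ratio $\rho_1/\rho_2$ is a suitably small constant, then
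\[
p\le\pi\quad\text{in $A$},\qquad p\ge c\pi\quad\text{in $A\cap D_R$}.
\]
Since $b$ is increasing, \eqref{eq:content} holds in all of $A$ up to a constant factor. Moreover $\int_{\R^d}|x-y|^{2-d}|y|^{\eps-d}\,dy=C|x|^{2-d+\eps}$, because $0<\eps<d-2$. Therefore
\begin{equation}\label{eq:potential}
\int_A|x-y|^{2-d}b(\pi(y))\,dy\le C\eps_1\tau\,\pi(x),\qquad x\in A\cap D_R.
\end{equation}

Let $\bar z$ solve $\pt\bar z=\cL g(\bar z)$ in $(-\tau,0]\times A$, with $\bar z(-\tau)=0$ and $g(\bar z)=p$ on $\partial A$. By the comparison principle, $0\le g(\bar z)\le p$ and $\bar z$ is nondecreasing in $t$. The function $Y=\int_{-\tau}^{-\tau/2}g(\bar z)\,dt$ has the boundary values $\tau p/2$, and $\cL Y=\bar z(-\tau/2)\le b(\pi)$. By \eqref{eq:potential} and the bound for the Green function,
\[
Y\ge\tau p/2-C\eps_1\tau\pi\qquad\text{in $A\cap D_R$}.
\]
We now fix $\eps_1$ small. As $\bar z$ is nondecreasing, there is $c_1\in(0,1/2)$ such that
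\[
g(\bar z)\ge2c_1\pi\qquad\text{in $[-\tau/2,0]\times(A\cap D_R)$}.
\]

By \eqref{eq:kato}, the function $\Theta=\int_{-\tau}^0(g(\bar z)-v)_+\,dt$ satisfies $\cL\Theta\ge0$ in $A$. It equals $\Theta_0$ on $\partial D_{\rho_1}$ and vanishes on $\partial D_{2R}$. So \eqref{eq:ball} and the maximum principle give $\Theta\le C\vt\tau p\le C\vt\tau\pi$. Using \eqref{eq:ball} directly in $D_{\rho_1}$, we conclude that
\[
\big|\{t\in(-\tau/2,0):v(t,x)<c_1\pi(x)\}\big|\le C\vt\tau\qquad\text{for a.e.\ $x\in D_R$}.
\]

\emph{Step 4: conclusion.} Put $\kappa=4\sigma_*$. Since $\sigma_*/\kappa_0=o(1)$, there is $c_2\in(0,1)$ such that $c_1\pi\ge\kappa$ in $D_{c_2R}$. By \eqref{eq:gain} and \eqref{eq:doubling}, Proposition \ref{prop:source} applies to $g$ and $\kappa$ with the parameters $64$ and $1/2$ in place of $C_0$ and $\vt$. Let $\theta'$ and $S'$ be the numbers it provides. As in \eqref{eq:Philow}, $S'\ge m(\sigma_*)/4$.

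Define $\tau'=c_2^2\eps_1\tau/4$ and $R'=(\tau'/S')^{1/2}$. Then $M^{-C}\le R'\le c_2R\le M^C$. The constant $\theta'$ and the ratio $\tau'/\tau$ do not depend on $\vt$, so we can fix $\vt$ such that $C\vt\tau\le\theta'\tau'/2$. For every $\tau''\in[\theta'\tau',\tau']$, Step 3 then shows that $v\ge\kappa$ on at least half of $(-\tau'',0)\times D_{R'}$. After rescaling by $R'$, this is the hypothesis of Proposition \ref{prop:source}. Hence $z^+$ makes progress in $[-cR'^2,0]\times D_{R'/2}$.

All radii and times used above lie between two fixed powers of $M$, and this determines $C_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the reductions in Section \ref{sec:setting}, we may assume that $G$ is bi-Lipschitz with $G'\le1$, and that $u$ solves the equation in a cylinder $Q_{r_0}$ with $|u|\le U$. We must estimate the oscillation of $G(u)$ in $Q_r$.

Suppose that $u^-\le u\le u^+$ in some $Q_r$, where $|u^\pm|\le U$, and let $\omega=G(u^+)-G(u^-)$. Then $z=(u-u^-)/\omega$ is a solution with
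\[
g(s)=\big(G(u^-+\omega s)-G(u^-)\big)/\omega.
\]
Fix $\bar\omega\in(0,2U]$, and let $M=M_0U/\bar\omega$ with a large constant $M_0$. As long as $\bar\omega/2\le\omega\le\bar\omega$, condition \eqref{eq:norm} holds. Proposition \ref{prop:step} then allows us to raise $u^-$ or to lower $u^+$, at the cost of replacing $r$ by $M^{-2C_1}r$. We count how many such steps can be made before $\omega<\bar\omega/2$. By symmetry it suffices to count the steps that raise $u^-$. In total they raise $G(u^-)$ by at most $\bar\omega$.

A step of type (P.1) raises $G(u^-)$ by at least $c\delta\bar\omega$. There are at most $C/\delta$ of these.

For any step, let $\Delta=\omega b(\delta)$, computed at the start of that step. This is the amount by which $u^-$ must rise for $G(u^-)$ to rise by $\delta\omega$. It lies between $\delta\bar\omega/2$ and $2U$. Divide the steps of type (P.3) into $O(\log M)$ classes, within each of which $\Delta$ varies by a factor of at most $2$. Any eight successive steps of one class raise $u^-$ by at least the value of $\Delta$ for the first of them. Hence they raise $G(u^-)$ by at least $\delta\bar\omega/2$, and each class has at most $C/\delta$ steps.

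Divide the steps of type (P.2) into $O(\log^2M)$ classes, within each of which both $\Delta$ and $\ell$ vary by a factor of at most $2$. A bounded number of successive steps of one class raise $G(u^-)$ by the value of $2\ell\omega$ for the first of them. They therefore raise $u^-$ by at least $\omega b(2\ell)\ge\Delta/\log^2M$. Consequently $C\log^2M$ successive steps of one class raise $u^-$ by the value of $\Delta$ for the first of them, and so raise $G(u^-)$ by $\delta\bar\omega/2$. Each class has at most $C\delta^{-1}\log^2M$ steps.

Altogether there are at most $C\delta^{-1}\log^4M$ steps. During them, $\log(1/r)$ increases by at most
\[
CM^\beta\log^5M\le CM^{1/\alpha}=C'(U/\bar\omega)^{1/\alpha}.
\]
Summing over $\bar\omega=2U,U,U/2,\dots$, we find that the oscillation of $G(u)$ in $Q_r$ is at most $2^{-n}U$ as soon as $\log(r_0/r)\ge C2^{n/\alpha}$. This proves the theorem.
\end{proof}

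\subsection{An example}
We finally show that the range of $\alpha$ is optimal, apart from the endpoint.

\begin{theorem}[\textbf{Optimality}]\label{thm:example}
Let $d\ge3$, $B=D_1$, $k=I$ and $G(u)=\max\{u,0\}$. There are a bounded weak solution of \eqref{eq:problem} and sequences $s_n\to T>0$ and $0\ne x_n\to0$ such that
\[
G(u(s_n,x_n))-G(u(s_n,0))\ge c\,\big|\log|x_n|\big|^{-2/(d-2)}.
\]
\end{theorem}

\begin{proof}
Let $a>0$ be small, depending on $d$. Take $u_0=-1$ in $D_{\rho_0}$ and $u_0=a$ elsewhere, with $\rho_0>0$ so small that $\int_Bu_0\,dx>0$. This is the radial one-phase Stefan problem, and its solution has the following standard form \cite{Du,Fr}. The temperature $w=G(u)$ is radial and nondecreasing in $|x|$, with $0\le w\le a$. There is a nonincreasing function $\rho(t)$ such that $u=w-\mathbf 1_{D_{\rho(t)}}$ and $w(t)=0$ in $D_{\rho(t)}$.

The function $\int_0^tw\,ds$ has the bounded Laplacian $u(t)-u_0$ and zero normal derivative, and its mean tends to infinity. So it cannot vanish at the origin for all $t$, and $T=\inf\{t:\rho(t)=0\}$ is finite. For $s<t$ we have $\Delta\int_s^tw\,dt'\ge1$ in $D_{\rho(s)}\setminus D_{\rho(t)}$. The maximum principle in a ball of radius $(\rho(s)-\rho(t))/2$ inside this set gives
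\begin{equation}\label{eq:speed}
(\rho(s)-\rho(t))^2\le8d(t-s)\sup_{(s,t)\times D_{\rho(s)}}w.
\end{equation}
Thus $\rho$ is continuous, $T>0$, and $\rho(t)^2\le(T-t)/2$ if $16da\le1$.

Let $\Gamma$ be the heat kernel. For large $n$ put $t_n=T-2^{-n}$ and
\[
F(t)=\int_Bw(t,x)\Gamma(T-t,x)\,dx,\qquad F_n=\sup_{t_n\le t<T}F(t)\in(0,a].
\]
By radial monotonicity, $w(t,x)\le CF(t)$ for $|x|\le\sqrt{T-t}\le1/2$. So \eqref{eq:speed} gives $\rho(t_n)-\rho(t_{n+1})\le C(2^{-n}F_n)^{1/2}$, and summation gives $\rho(t_n)^2\le C2^{-n}F_n$.

Since $\pt w-\Delta w=\pt\mathbf 1_{D_{\rho(t)}}$ and $\partial_\nu\Gamma\le0$ on $\partial B$, we have for $t_n\le t\le t_{n+1}$
\[
F(t_{n+1})\ge F(t)-C2^{nd/2}\rho(t_n)^d\ge F(t)-CF_n^{d/2}.
\]
Hence $F_{n+1}\ge F_n-CF_n^{d/2}$, where $C$ depends only on $d$. For small $a$ this implies $F_{n+1}^{-(d-2)/2}\le F_n^{-(d-2)/2}+C$, and therefore $F_n\ge cn^{-2/(d-2)}$.

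Choose $s_n\in[t_n,T)$ with $F(s_n)\ge F_n/2$, and let $|x_n|=n2^{-n/2}$. Radial monotonicity gives $F(s_n)\le w(s_n,x_n)+Ce^{-n^2/8}$. Since $w(s_n,0)=0$ and $|\log|x_n||$ is comparable to $n$, the theorem follows.
\end{proof}

\end{document}
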